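\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}\quad}

\begin{document}
\title{Closed characteristics of almost periodic Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two existence theorems for closed characteristics. They hold in every dimension and need no filling, stability or non-degeneracy. First, the characteristic flow of an exact or rational Hamiltonian structure has a closed orbit as soon as it returns once, uniformly, close enough to the identity. This proves the Weinstein conjecture for all $C^0$-rigid Reeb flows on all closed contact manifolds. Second, a Hamiltonian flow which is $C^0$-close to a locally free circle action with orbit space $B$ has more closed orbits on its energy level than the cup-length of $B$. This is the Hamiltonian form of Seifert's stability theorem, in Seifert's own topology.
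\end{abstract}
\maketitle

\section{Introduction}

Since Hofer's paper \cite{Ho}, holomorphic curves have been the main tool for finding closed characteristics. A Hamiltonian structure on a closed manifold $M$ of dimension $2n-1$ is a closed $2$-form $\omega$ of maximal rank, and its characteristics are the trajectories of a vector field $X$ with
$$\iota_X\omega=0 .$$
Weinstein \cite{We3} conjectured that one of them is closed when $\omega=d\lambda$ for a contact form $\lambda$. This is known for hypersurfaces in $\R^{2n}$ \cite{Vi} and in dimension three \cite{Ta}; see \cite{Hu} for a recent survey. Symplectic Field Theory turns the degeneration of a family of curves into a closed orbit, by the compactness theorem of Bourgeois, Eliashberg, Hofer, Wysocki and Zehnder \cite{BEHWZ}. The family has to be supplied by the topology of the contact structure or of a filling, and for a general contact manifold of dimension at least five no source of it is known. Outside the contact class closed characteristics need not exist, even on hypersurfaces in $\R^{2n}$ \cite{Gi3,S4}.

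Our aim is to replace the topological hypothesis by a dynamical one. Call a flow $\varphi_t$ \emph{rigid} if $\varphi_{T_j}\to\mathrm{id}$ uniformly for some sequence $T_j\ge1$. We will see that \emph{a rigid characteristic flow has a closed orbit whenever the class of $\omega$ is rational}. In particular this holds for rigid Reeb flows on any closed contact manifold, and for rigid flows on any closed hypersurface in $\R^{2n}$. Rationality cannot be dropped. No control of the derivatives of $\varphi_{T_j}$ is assumed. The fast approximation method of Anosov and Katok \cite{AK} is the standard way to construct smooth flows with few periodic orbits, and it produces rigid flows. So it cannot lead to a counterexample to the Weinstein conjecture.

When the flow follows a circle action during the whole period, we can also count the orbits. Seifert \cite{Se} proved that a vector field $C^0$-close to the Hopf field on $S^3$ has a closed orbit, and Fuller \cite{Fu} extended this to circle fibrations whose base $B$ has non-zero Euler characteristic. For Hamiltonian perturbations, Weinstein \cite{We1,We2}, Moser \cite{Mo} and Bottkol \cite{Bo} obtained Lusternik--Schnirelmann bounds for any base; see also \cite{BR}. They use the implicit function theorem, so the vector fields must be $C^1$-close. Ginzburg \cite{Gi1,Gi2} stated the problem for closed $2$-forms and treated $C^0$-small perturbations when $B$ is a surface. We prove that \emph{in every dimension, a $C^0$-small exact perturbation of the $2$-form has at least $\cl(B)+1\ge n$ closed characteristics}, where $\cl$ is the rational cup-length and $B$ may be an orbifold. To our knowledge the $C^0$ problem was open for $n>2$. For trivial fibrations it is the Arnold conjecture for $C^0$-small Hamiltonian isotopies, proved by Weinstein \cite{We4}. Related bounds for Reeb flows, under other hypotheses, are in \cite{Ru,Ke,CGG}.

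We do not prove the Weinstein conjecture in general. Our first theorem concerns one flow, and says nothing about the other Reeb flows of the same contact structure.

The proofs start from Weinstein's idea \cite{We1} of viewing a map near the identity as a Lagrangian submanifold of a cotangent bundle, which Sandon \cite{Sa} applied to small contact isotopies. For a rigid flow no small isotopy to the identity is available. The Lagrangian is still embedded and exact, however, and this is all that Gromov's intersection theorem \cite{Gr} requires. For the second theorem we break the orbits into $k$ pieces, as in \cite{Ch}, and use the cyclic symmetry of the resulting function, as in \cite{FSZ}. With coefficients in $\F_k$ this symmetry recovers the classes of $B$ that vanish on $M$. The function need not be close to the unperturbed one. Only the Lagrangian which it generates is close, and this is enough to build an isolating block in the sense of \cite{CZ}.

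\runin{Outline of the paper}
Section \ref{s:ham} contains definitions and examples. In Section \ref{s:lag} we recall three facts about Lagrangian submanifolds of cotangent bundles. In Section \ref{s:ret} we associate a Lagrangian with a return of the flow, and in Section \ref{s:broken} we construct a finite-dimensional variational problem for flows near a circle action. The main theorems are stated and proved in Section \ref{s:main}. Section \ref{s:other} contains further consequences. Appendix \ref{s:app} records the form of Lusternik--Schnirelmann theory that we use.

\section{Hamiltonian structures}\label{s:ham}

\subsection{Characteristic flows}
Throughout, $M$ is a closed connected oriented manifold of dimension $2n-1\geq3$ with a Riemannian metric. Let $\omega$ be a Hamiltonian structure on $M$. We fix a nowhere vanishing vector field $X$ in its kernel, with flow $\varphi_t$, and a $1$-form $\theta$ with $\theta(X)=1$. The flow preserves $\omega$ and the volume form $\theta\wedge\omega^{n-1}$. We do not assume the symmetry (or stability) condition $\iota_Xd\theta=0$ of \cite{BEHWZ}.

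The structure is \emph{rational} if the integrals of $\omega$ over $H_2(M;\Z)$ form a discrete subgroup of $\R$. Exact structures are rational. They include $d\lambda$ for a contact form $\lambda$, and the restriction of the symplectic form to a closed hypersurface in an exact symplectic manifold.

Our sign convention for Hamiltonian vector fields is $\iota_{X_H}\Omega=-dH$, and cotangent bundles carry the form $dp\wedge dq$.

\subsection{Rigid flows}
An \emph{$\e$-return} is a continuous function $T\colon M\to[1,\infty)$ such that
$$\dist\big(x,\varphi_{T(x)}(x)\big)<\e\quad\text{for all }x\in M .$$
From now on we call the flow \emph{rigid} if it has an $\e$-return for every $\e>0$. This is more general than the definition in the introduction, because the time may depend on the point.

\begin{example}\label{ex:equi}
Equicontinuous flows are rigid. Indeed, by the Arzel\`a--Ascoli theorem some two maps $\varphi_i,\varphi_j$ with integers $i<j$ are $\e$-close, and then $j-i$ is an $\e$-return.
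\end{example}

\begin{example}
Suppose that $\varphi$ is a limit of flows $\varphi^j$ with $\varphi^j_{T_j}=\mathrm{id}$ and $T_j\geq 1$, and that the convergence is so fast that $\varphi_{T_j}$ is $1/j$-close to $\varphi^j_{T_j}$. Then $\varphi$ is rigid. This is the scheme of \cite{AK}. It gives, for instance, ergodic Reeb flows on spheres \cite{Ka}, so rigid flows can be far from equicontinuous.
\end{example}

\begin{example}\label{ex:zeh}
Let $\omega$ be a constant form on $T^{2n-1}$ whose kernel is an irrational line \cite{Ze}. The flow is rigid and has no closed orbit. This structure is not rational.
\end{example}

\subsection{Periodic structures}\label{s:per}
Let $\rho_t$, $t\in\R/\Z$, be a locally free circle action on $M$, generated by $X_0$. Let $\omega_0$ be a Hamiltonian structure with kernel $\R X_0$, and set $B=M/S^1$. Choose an invariant $1$-form $\theta$ with $\theta(X_0)=1$. For small $a>0$,
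$$W=M\times(-a,a),\qquad\Omega=\omega_0+d(r\theta)$$
is a symplectic manifold, on which the coordinate $r$ generates $\rho$. This is the normal form of a Hamiltonian circle action near a compact connected regular level. We measure distances in $W$ with an invariant product metric.

Let $\cl(B)$ be the largest number of classes of positive degree in $H^*(B;\Q)$ with non-zero product. The form $\omega_0$ defines a class in $H^2(B;\R)$, and $\int_M\theta\wedge\omega_0^{n-1}\neq0$. Hence $\cl(B)\ge n-1$.

We fix an odd prime $k$ with the following two properties, which hold for all large primes. It exceeds the orders of all isotropy groups, and $H^*(B;\F_k)$ contains $\cl(B)$ classes of positive degree with non-zero product. The subgroup $\Z_k\subset S^1$ then acts freely on $M$.

\begin{lemma}\label{l:gysin}
The map $H^*(B;\F_k)\to H^*(M/\Z_k;\F_k)$ is injective, and the dimension of the second space is twice that of the first.
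\end{lemma}

\begin{proof}
The isotropy groups have orders prime to $k$, so $H^*(B;\F_k)=H^*_{S^1}(M;\F_k)$. The space $M\times_{\Z_k}ES^1$ is homotopy equivalent to $M/\Z_k$. It is a circle bundle over $M\times_{S^1}ES^1$ whose Euler class is divisible by $k$. Apply the Gysin sequence.
\end{proof}

\section{Lagrangian submanifolds of cotangent bundles}\label{s:lag}

Let $V$ be a closed connected Riemannian manifold and $\pi\colon T^*V\to V$ the projection. We quote three results.

\begin{theorem}[Gromov \cite{Gr}]\label{t:gr}
Every closed embedded exact Lagrangian submanifold of $T^*V$ intersects the zero section.
\end{theorem}

\begin{theorem}[Membrez--Opshtein \cite{MO}]\label{t:mo}
Let $\iota\colon V\to T^*V$ be a Lagrangian embedding with image in $\{|p|\le R\}$, such that $\pi\circ\iota$ is homotopic to the identity. Then for every loop $\gamma$ in $V$,
$$\Big|\int_{\iota\circ\gamma}p\,dq\Big|\le R\cdot\operatorname{length}(\gamma).$$
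\end{theorem}

Theorem \ref{t:mo} will be needed only for structures that are rational but not exact.

A function $S(m,\xi)$ on $V\times\R^d$ \emph{generates} a Lagrangian $L$ if $0$ is a regular value of $\partial_\xi S$ and the map $(m,\xi)\mapsto(m,\partial_mS)$ is a diffeomorphism from the \emph{fibre-critical set} $\{\partial_\xi S=0\}$ onto $L$.

\begin{theorem}[Sikorav \cite{Si}; see also \cite{Th}]\label{t:si}
Let $L_t$, with $t$ in a compact interval, be the image of the zero section under the isotopy of a compactly supported Hamiltonian $K_t$. There is a smooth family of functions $S_t$ generating $L_t$, and a non-degenerate quadratic form $q$ on $\R^d$, such that $\partial_\xi(S_t-q)$ is bounded.
\end{theorem}

After adding a function of $t$ to $S_t$, we may assume the Hamilton--Jacobi equation
\begin{equation}\label{e:hj}
\partial_tS_t=-K_t(m,\partial_mS_t)\quad\text{on the fibre-critical set.}
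\end{equation}
Indeed, giving $t$ either of the momenta $\partial_tS_t$ or $-K_t$ turns $\bigcup_tL_t$ into a Lagrangian in $T^*(V\times\R)$. The difference $h$ of the two momenta therefore satisfies $dh\wedge dt=0$, and $L_t$ is connected.

\section{The Lagrangian of a return}\label{s:ret}

\subsection{A symplectic neighborhood of the diagonal}
Let $\omega$ be any Hamiltonian structure. For small $\nu>0$ the set
$$D=\{(x,\exp_xv)\ :\ v\in\ker\theta_x,\ |v|<\nu\}\subset M\times M$$
is a hypersurface which contains the diagonal $\Delta$ and is transverse to $(0,X)$. The kernel of $\pr_2^*\omega-\pr_1^*\omega$ is spanned by $(X,0)$ and $(0,X)$. Its restriction $\sigma$ to $D$ therefore has a one-dimensional kernel, on which $\pr_1^*\theta$ does not vanish. It follows that
$$\sigma+d(r\,\pr_1^*\theta)$$
is symplectic near $D\times\{0\}$ in $D\times\R$. The submanifold $\Delta\times\{0\}$ is Lagrangian. By Weinstein's neighborhood theorem there is a symplectic embedding $\Xi$ of a neighborhood of $\Delta\times\{0\}$ into $T^*M$, with $\Xi(x,x,0)=0_x$. We decrease $\nu$ so that $\Xi$ is defined on $D\times\{0\}$. All these choices are made before any return is given.

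\subsection{Returns}
\begin{lemma}\label{l:straight}
For every $\nu'\in(0,\nu)$ there is $\e>0$ with the following property. Given an $\e$-return $T_0$, there are a smooth function $T$ with $|T-T_0|<1/2$ and a smooth section $v$ of $\ker\theta$ with $|v|<\nu'$ such that
$$\varphi_{T(x)}(x)=\exp_xv(x).$$
\end{lemma}

\begin{proof}
By transversality there is a smooth function $s(x,y)$, defined near $\Delta$ and vanishing on $\Delta$, such that $(x,\varphi_{s(x,y)}(y))\in D$. Put
$$T(x)=T_0(x)+s\big(x,\varphi_{T_0(x)}(x)\big).$$
For small $\e$ this function and the corresponding $v$ satisfy the required bounds. The function $T$ is a continuous solution of $(x,\varphi_t(x))\in D$. This equation is transverse in $t$, so $T$ is smooth by the implicit function theorem.
\end{proof}

Set $f(x)=\varphi_{T(x)}(x)$ and define
$$\iota\colon M\to T^*M,\qquad\iota(x)=\Xi(x,f(x),0).$$

\begin{proposition}\label{p:lag}
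The map $\iota$ is a Lagrangian embedding, and $\pi\circ\iota$ is homotopic to the identity. For each loop $\gamma$ in $M$, the integral of $p\,dq$ over $\iota\circ\gamma$ equals the integral of $\omega$ over a torus mapped to $M$.
\end{proposition}

\begin{proof}
The map $x\mapsto(x,f(x))$ is a graph, so $\iota$ is an embedding, however large the derivatives of $f$ may be. The pull-back of $\omega$ under $(x,t)\mapsto\varphi_t(x)$ is the pull-back of $\omega$ under the projection to $M$. Hence $f^*\omega=\omega$, and $\iota$ is Lagrangian.

The maps $\iota_s(x)=\Xi(x,\exp_x(sv(x)),0)$, $0\le s\le1$, join the zero section to $\iota$. By Stokes' theorem the integral of $p\,dq$ over $\iota\circ\gamma$ is the $\sigma$-area of the cylinder $(s,u)\mapsto(\gamma(u),\exp(sv(\gamma(u))))$. The first component of this cylinder has rank at most one. The integral is thus the $\omega$-area of
$$(s,u)\mapsto\exp\big(sv(\gamma(u))\big).$$
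The cylinder $(s,u)\mapsto\varphi_{sT(\gamma(u))}(\gamma(u))$ has the same boundary, and $\omega$ vanishes on it. Together the two cylinders form the required torus.
\end{proof}

\section{Broken orbits near a circle action}\label{s:broken}

We use the notation of Section \ref{s:per}. Let $H\colon W\to\R$ be a smooth function with flow $\phi^t$. We say that $H$ is \emph{$\delta$-close to $r$} if
\begin{equation}\label{e:close}
|H-r|<\delta\ \text{ on }W,\qquad\dist(\phi^t(z),\rho_t(z))<\delta\ \text{ for }|H(z)|\le\tfrac a2,\ |t|\le1 .
\end{equation}
For $\delta<a/8$, which we always assume, the set $\{|H|\le a/2\}$ is compact.

The constants below are chosen in the following order: first a small $b>0$, then a radius $\nu>0$, and finally $\delta$. We write $o(1)$ for a quantity which tends to $0$ with $\delta$, uniformly in all $H$ that satisfy \eqref{e:close}.

\subsection{Short orbits}
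Take $4b$ smaller than $1$ and than the least period of any orbit of $\rho$. A closed orbit of $\phi$ on $\{H=0\}$ is \emph{short} if it has a period $\tau\in[1-b,1+b]$, not necessarily the minimal one. It is \emph{non-degenerate} if the linearized return map over the time $\tau$ on the energy level does not have the eigenvalue $1$.

\begin{lemma}\label{l:period}
For small $\delta$, the period $\tau$ of a short orbit is unique, and $\tau=1+o(1)$.
\end{lemma}

\begin{proof}
If $\phi^\tau(z)=z$, then $\dist(\rho_{\tau-1}(z),z)<2\delta$, which gives $\tau=1+o(1)$. An orbit with two such periods has a period at most $2b$, and hence one in $[2b,4b]$. This is impossible for small $\delta$, because for $t\in[2b,4b]$ the map $\rho_t$ moves every point by a definite amount.
\end{proof}

\subsection{The cyclic Lagrangian}
Choose a symplectic embedding $\Theta$ of a neighborhood of the diagonal in $(W\times W,\pr_2^*\Omega-\pr_1^*\Omega)$ into $T^*W$, with $\Theta(z,z)=0_z$ and with derivative
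\begin{equation}\label{e:mid}
(u,v)\mapsto\Big(\frac{u+v}2,\ \Omega(v-u,\cdot)\Big)
\end{equation}
along the diagonal. This is Weinstein's neighborhood theorem, with the antidiagonal as the Lagrangian complement.

The group $\Z_k$ acts on $W^k$ by the cyclic shift $s$, and indices are taken modulo $k$. Set
$$C=\{z\in W^k\ :\ z_{i+1}=\rho_{1/k}(z_i)\text{ for all }i\},\qquad C_0=\{z\in C\ :\ r(z_1)=0\}.$$
The map $z\mapsto z_1$ identifies $C_0$ with $M$, and the shift with $\rho_{1/k}$. Near $C_0$ consider the equivariant Lagrangian embedding
\begin{equation}\label{e:cyc}
z\mapsto\big(\Theta(z_i,\rho_{-1/k}(z_{i+1}))\big)_{i=1}^k\in T^*(W^k).
\end{equation}

At a point $z\in C_0$ we identify all the spaces $T_{z_i}W$ with $T=T_{z_1}W$ by means of $d\rho$. This is consistent because $\rho_1=\mathrm{id}$. Then
$$T_zW^k=T\otimes\R^k=T_zC\oplus(T\otimes\R^k_0),$$
where $\R^k_0$ consists of the vectors whose coordinates sum to zero.

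\begin{lemma}\label{l:Q}
Near $C_0$, the image of \eqref{e:cyc} is the graph of $dQ$ for a $\Z_k$-invariant function $Q$ such that $Q$ and $dQ$ vanish on $C$. Along $C_0$ the Hessian of $Q$ is non-degenerate on $T\otimes\R^k_0$, and its positive and negative eigenbundles are orientable.
\end{lemma}

\begin{proof}
By \eqref{e:mid}, the derivative of \eqref{e:cyc} sends $u\in T\otimes\R^k$ to the base vector $m=\frac12(1+s)u$ with the covectors $\Omega(u_{i+1}-u_i,\cdot)$. Since $k$ is odd, $1+s$ is invertible. The image is therefore the graph of an invariant closed $1$-form near $C_0$. This form vanishes on $C$, so it is $dQ$ with $Q|_C=0$. The Hessian is
$$(m,m')\mapsto\sum_i\Omega((Am)_i,m'_i),\qquad A=2(s-1)(s+1)^{-1}.$$
The matrix $A$ is skew-symmetric, and it is invertible on $\R^k_0$. Choose a $\rho$-invariant complex structure $J$ compatible with $\Omega$. Then $J\otimes1$ preserves both the Hessian and the associated metric, so the eigenbundles for this metric are complex.
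\end{proof}

\subsection{Generating one step}
Choose a smooth function $h$ supported in $[-3a/8,3a/8]$, with $|h'|\le1$ and $h(x)=x$ for $|x|\le a/8$. Let $\hat\phi_t$ and $\hat\rho_t$ be the flows of $h\circ H$ and $h\circ r$. They are compactly supported. Since
$$\hat\phi_t(z)=\phi^{th'(H(z))}(z),\qquad\hat\rho_t(z)=\rho_{th'(r(z))}(z),$$
they are $o(1)$-close for $|t|\le1$. Choose a smooth function $\alpha$ on $[0,1+b]$ with $\alpha(0)=0$, $|\alpha(t)-t|\le2b$, and $\alpha=1$ on $[1-b,1+b]$. Define
$$g_t=\hat\rho_{-\alpha(t)/k}\circ\hat\phi_{t/k}.$$
This Hamiltonian isotopy is $o(1)$-close to $\hat\rho_{(t-\alpha(t))/k}$. For small $b$ and $\delta$, its graphs lie in the domain of $\Theta$.

Regard $W$ as an open subset of the closed manifold $V=M\times S^1$. The Lagrangians $L_t=\Theta(\operatorname{graph}g_t)$ extend by the zero section to $T^*V$. They are moved by a compactly supported Hamiltonian, namely the Hamiltonian of $g_t$ on the second factor, cut off away from the graphs. Let $S_t$ be the generating family given by Theorem \ref{t:si}, normalized by \eqref{e:hj}.

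Let $\tau\in[1-b,1+b]$ and $|r(z)|\le a/16$. For small $\delta$ we have
\begin{equation}\label{e:step}
g_\tau(z)=\rho_{-1/k}(\phi^{\tau/k}(z)),\qquad\partial_\tau S_\tau=-H(z)/k,
\end{equation}
where the second equation holds at the fibre-critical point corresponding to $\Theta(z,g_\tau(z))$.

In the unperturbed case $H=r$ we have $g_\tau=\hat\rho_{(\tau-1)/k}$. If $b$ is small, then $L_\tau$ is the graph of $dS^0_\tau$ for a function $S^0_\tau$ on $V$. We normalize it by \eqref{e:hj} and by $S^0_1=0$. Then $\partial_\tau S^0_\tau=-r/k$ at $\tau=1$, near $\{r=0\}$.

\subsection{The discrete action}\label{s:action}
Put $\Sigma=C_0\times\{1\}\subset W^k\times\R$. Near $\Sigma$ define the $\Z_k$-invariant functions
$$G(m,\tau)=\sum_{i=1}^kS^0_\tau(m_i)-Q(m),\qquad F(m,\tau,\xi)=\sum_{i=1}^kS_\tau(m_i,\xi_i)-Q(m),$$
where $\xi\in(\R^d)^k$. The variable $\tau$ is a Lagrange multiplier for the energy. We have
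$$G=-Q(m)-(\tau-1)\frac1k\sum_ir(m_i)+O((\tau-1)^2).$$
Thus $dG=0$ on $\Sigma$. The normal bundle of $\Sigma$ is
$$E=(T\otimes\R^k_0)\oplus\langle\partial_r,\partial_\tau\rangle,$$
and the two summands are orthogonal for the Hessian of $G$. Lemma \ref{l:Q} describes the Hessian on the first one. On the second it has the matrix $\left(\begin{smallmatrix}0&-1\\-1&*\end{smallmatrix}\right)$, whose negative eigenline is never the line of $\partial_r$ and is therefore a trivial bundle. So the Hessian is non-degenerate on $E$, and $E$ splits equivariantly into eigenbundles $E_+\oplus E_-$ with $E_-$ orientable.

Identify a neighborhood of $\Sigma$ equivariantly with a neighborhood of the zero section in $E$. Write $y=(y_+,y_-)$ for the fibre coordinate and $|y|=\max(|y_+|,|y_-|)$. Set
$$P=\{|y|\le\nu\},\qquad Y=(y_+,-y_-),$$
where $Y$ is a vector field along the fibres of $E$. For small $\nu$ there is $c>0$ such that
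\begin{equation}\label{e:Y}
dG(Y)\ge c|y|^2\quad\text{on }P .
\end{equation}
We take $b$ and $\nu$ so small that \eqref{e:step} applies to every $z$ for which $\Theta(z,g_\tau(z))$ lies over a component $m_i$ of a point $(m,\tau)\in P$.

\begin{lemma}\label{l:near}
At every point of $P\times(\R^d)^k$ where $\partial_\xi F=0$, the differential of $F$ along $P$ is $dG+o(1)$. In particular, for small $\delta$, we have $dF(Y)>0$ at those of these points where $|y|\ge\nu/2$.
\end{lemma}

\begin{proof}
At such a point $(m_i,\partial_mS_\tau)=\Theta(z_i,g_\tau(z_i))$ for some $z_i$, and $\partial_\tau S_\tau=-H(z_i)/k$. By \eqref{e:close} these are $o(1)$-close to $\Theta(z_i,\rho_{(\tau-1)/k}(z_i))$ and $-r(z_i)/k$. The latter are the derivatives of $S^0$ at a point $o(1)$-close to $(m_i,\tau)$. The first claim follows from the uniform continuity of $dS^0$, and the second from \eqref{e:Y}.
\end{proof}

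\begin{lemma}\label{l:crit}
For small $\delta$, the critical points of $F$ on $P\times(\R^d)^k$ correspond bijectively to the points on short orbits. Each short orbit gives a smooth $\Z_k$-invariant circle of critical points, whose image under $P\to\Sigma=M\to B$ has diameter $o(1)$. If the orbit is non-degenerate, then the circle is a Morse--Bott critical manifold.
\end{lemma}

\begin{proof}
The equation $\partial_\xi F=0$ produces points $z_i$ as in the previous proof, and $\xi$ is determined by the $z_i$ and $\tau$. The equation $\partial_mF=0$ says that $(\Theta(z_i,g_\tau(z_i)))_i$ lies in the image of \eqref{e:cyc}. By \eqref{e:step} this means that
$$z_{i+1}=\phi^{\tau/k}(z_i)\quad\text{for all }i .$$
All the values $H(z_i)$ are then equal, and $\partial_\tau F=0$ says that they vanish. So $z_1$ lies on a short orbit.

Conversely, let $z_1$ lie on a short orbit. Its period $\tau$ is unique by Lemma \ref{l:period}. By the same lemma and \eqref{e:close}, the resulting point $(m,\tau)$ is $o(1)$-close to $\Sigma$, so it belongs to $P$. The whole orbit is $o(1)$-close to an orbit of $\rho$, which gives the bound on the diameter.

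The kernel of the Hessian of $F$ is obtained by linearizing these equations. It consists of the pairs $(u_1,\dot\tau)$ with $dH(u_1)=0$ and $d\phi^\tau(u_1)+\dot\tau X_H=u_1$. For a non-degenerate orbit this forces $u_1\in\R X_H$ and $\dot\tau=0$.
\end{proof}

\section{Existence theorems}\label{s:main}

\subsection{Statement of main theorems}

\begin{theorem}\label{t:A}
Let $\omega$ be a rational Hamiltonian structure on a closed manifold. There is $\e>0$ such that, if the characteristic flow has an $\e$-return $T_0$, then
$$\varphi_t(x)=x\quad\text{for some $x$ and $t$ with }|t-T_0(x)|<1/2 .$$
If $\omega$ is exact, then the homology class of this closed orbit is torsion. In particular, every rigid characteristic flow of a rational structure has a closed orbit.
\end{theorem}

For Reeb flows the torsion statement gives the conjecture in the strong form of \cite{ACH}, which asks for a null-homologous collection of orbits. Example \ref{ex:zeh} shows that rationality is needed. Some hypothesis on the flow is needed as well, since the horocycle flow of a closed hyperbolic surface is the characteristic flow of an exact structure and has no closed orbit.

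The next two theorems use the notation of Section \ref{s:per}.

\begin{theorem}\label{t:B}
For every sufficiently small $b>0$ there is $\delta>0$ such that every Hamiltonian which is $\delta$-close to $r$, in the sense of \eqref{e:close}, has at least $\cl(B)+1\ge n$ geometrically distinct short orbits on its zero level. If all short orbits are non-degenerate, then there are at least $\dim H^*(B;\Q)$ of them.
\end{theorem}

\begin{theorem}\label{t:C}
Let $\omega_0$ be a Hamiltonian structure whose characteristics are the orbits of a locally free circle action with orbit space $B$. Every closed $2$-form $\omega$ which is cohomologous and sufficiently $C^0$-close to $\omega_0$ has at least $\cl(B)+1\ge n$ closed characteristics near the orbits of the action. If the closed characteristics of $\omega$ are non-degenerate, then there are at least $\dim H^*(B;\Q)$ of them.
\end{theorem}

For the Hopf action both bounds equal $n$, and they are attained by irrational ellipsoids close to the round sphere.

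\subsection{Proof of Theorem \ref{t:A}}

\subsubsection*{Step 1: Exactness}
Let $\iota$ be the Lagrangian embedding of Proposition \ref{p:lag}. If $\omega$ is exact, then its integral over every torus vanishes, and $\iota$ is exact.

In general the periods of $\iota^*(p\,dq)$ lie in the discrete group of periods of $\omega$. Fix loops $\gamma_1,\dots,\gamma_l$ which generate $H_1(M;\Z)$. By Lemma \ref{l:straight}, the image of $\iota$ lies in $\{|p|\le R\}$, where $R\to0$ as $\e\to0$. By Theorem \ref{t:mo}, the period over $\gamma_j$ is at most $R\cdot\operatorname{length}(\gamma_j)$ in absolute value. For small $\e$ all these periods therefore vanish, and $\iota$ is exact again.

\subsubsection*{Step 2: The closed orbit}
By Theorem \ref{t:gr}, some point $\iota(x)$ lies on the zero section, which is $\Xi(\Delta\times\{0\})$. Since $\Xi$ is injective, $f(x)=x$. Thus $x$ is periodic with period $T(x)>1/2$.

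\subsubsection*{Step 3: The homology class}
Close the orbit segment from $x$ to $f(x)$ by the geodesic $\exp_x(sv(x))$. The homology class $\kappa$ of this loop does not depend on $x$, so it is the class of the orbit found in Step 2. Fix in advance closed $1$-forms which represent a basis of $H^1(M;\Z)$. If $\kappa$ is not torsion, then one of them, say $\beta$, satisfies $\beta(\kappa)\ge1$ after a change of sign. For small $\e$ the closing geodesic contributes less than $1/2$, so
$$\int_0^{T(x)}\beta(X)(\varphi_t(x))\,dt\ge\tfrac12\quad\text{for all }x .$$
The function $T$ is bounded. Concatenating such segments, we see that the time averages of $\beta(X)$ over long intervals are bounded below by a positive constant, uniformly in $x$. Hence $\beta(X)$ has positive mean for the invariant volume $\theta\wedge\omega^{n-1}$. But if $\omega$ is exact, then
$$\int_M\beta(X)\,\theta\wedge\omega^{n-1}=\int_M\beta\wedge\omega^{n-1}=0 .$$
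This contradiction completes the proof.\qed

\subsection{Proof of Theorems \ref{t:B} and \ref{t:C}}

\subsubsection*{Step 1: An isolating block}
Let $F$ be the function of Section \ref{s:action}. Choose linear coordinates on $\R^d$ in which $q$ is diagonal with entries $\pm1$. They give a $\Z_k$-invariant splitting $\xi=(\xi_+,\xi_-)$ of $(\R^d)^k$, such that $\nabla_\xi F-2(\xi_+,-\xi_-)$ is bounded. For large $R$, the compact set
$$N=P\times\{|\xi_+|\le R,\ |\xi_-|\le R\}$$
contains all critical points of $F$ in its interior. Moreover $\langle\nabla_\xi F,\xi_+\rangle>0$ where $|\xi_+|=R$, and $\langle\nabla_\xi F,\xi_-\rangle<0$ where $|\xi_-|=R$.

Take an invariant metric on $P$ and an invariant function $\chi\colon P\to[0,1]$ which equals $1$ for $|y|\le\nu/2$ and vanishes near $\partial P$. For a constant $c_1>0$ set
$$Z=\chi\,\nabla_PF+(1-\chi)\,Y+c_1\nabla_\xi F .$$
Then
$$dF(Z)=\chi|\nabla_PF|^2+(1-\chi)\,dF(Y)+c_1|\nabla_\xi F|^2 .$$
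Over $\{|y|\ge\nu/2\}$, Lemma \ref{l:near} shows that the sum of the first two terms is positive wherever $\nabla_\xi F=0$. By compactness, $dF(Z)>0$ on this whole part of $N$ when $c_1$ is large. Over $\{|y|\le\nu/2\}$ the field $Z$ is a gradient of $F$. The constants $R$ and $c_1$ may depend on $H$.

Near $\partial P$ the field $Z$ projects to $Y$. So the flow of $-Z$ is transverse to all faces of $N$, and it leaves $N$ exactly through
$$N^-=\{|y_-|=\nu\}\cup\{|\xi_-|=R\}.$$

\subsubsection*{Step 2: Cohomology of the block}
The group $\Z_k$ acts freely on $N$, because it acts freely on $\Sigma=M$. It preserves $F$ and $Z$. Denote the quotient pair by $(\bar N,\bar N^-)$. The pair $(N,N^-)$ is equivariantly homotopy equivalent to the disc and sphere bundles of the sum of $E_-$ and a trivial bundle over $M$. This bundle is orientable. Its quotient is also orientable, since the covering has odd degree. By the Thom isomorphism,
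$$H^*(\bar N,\bar N^-;\F_k)=\mu\cdot H^*(M/\Z_k;\F_k)$$
is a free module with one generator $\mu$.

\subsubsection*{Step 3: Counting}
We may assume that there are finitely many short orbits. By Lemma \ref{l:crit}, the critical set of $F$ in $\bar N$ consists of one circle for each of them, and $F$ is constant on each circle. Cover the compact orbifold $B$ by finitely many contractible open sets. For small $\delta$, the image in $B$ of each critical circle lies in one of these sets. Hence the pull-back of any class of positive degree in $H^*(B;\F_k)$ vanishes on a neighborhood of the critical set.

Put $\ell=\cl(B)$, and choose such classes $\alpha_1,\dots,\alpha_\ell$ with non-zero product. By Lemma \ref{l:gysin} and Step 2 we have $\mu\alpha_1\cdots\alpha_\ell\ne0$. Lemma \ref{l:ls} now gives at least $\ell+1$ critical values, and so at least $\ell+1$ short orbits.

If the short orbits are non-degenerate, then each critical circle contributes at most $2$ to the Morse--Bott inequalities for $(\bar N,\bar N^-)$. By Lemma \ref{l:gysin} and Step 2,
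$$\dim H^*(\bar N,\bar N^-;\F_k)=2\dim H^*(B;\F_k)\ge2\dim H^*(B;\Q).$$
This proves Theorem \ref{t:B}.

\subsubsection*{Step 4: From forms to Hamiltonians}
Let $\omega$ be as in Theorem \ref{t:C}. Write $\omega-\omega_0=d\eta$, where $\eta$ is the coexact primitive. The elliptic $L^p$-estimate with $p>\dim M$ and the Sobolev embedding give
$$\|\eta\|_{C^0}\le\mathrm{const}\cdot\|\omega-\omega_0\|_{C^0}.$$
Fix a compactly supported function $\zeta(r)$ which equals $1$ near $0$, and set $\Omega_s=\Omega+s\,d(\zeta\eta)$ for $0\le s\le1$. These forms are $C^0$-close to $\Omega$, and so they are symplectic. Moser's vector field is the $\Omega_s$-dual of $-\zeta\eta$. It is $C^0$-small and compactly supported. Its time-one map $\Psi$ is therefore $C^0$-close to the identity, and $\Psi^*\Omega_1=\Omega$.

The Hamiltonian vector field of $r$ with respect to $\Omega_1$ is $C^0$-close to $X_0$. By Gronwall's inequality, applied with the Lipschitz constant of $X_0$, its flow is $C^0$-close to $\rho_t$ for $|t|\le1$. The map $\Psi$ conjugates this flow to the $\Omega$-flow of $H=r\circ\Psi$. Thus $H$ satisfies \eqref{e:close} once $\|\omega-\omega_0\|_{C^0}$ is small enough. Finally, $\Psi$ maps the orbits on $\{H=0\}$ to the characteristics of $\Omega_1|_{M\times\{0\}}=\omega$. Theorem \ref{t:C} now follows from Theorem \ref{t:B}.\qed

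\section{Other existence results}\label{s:other}

\subsection{Growth of aperiodic flows}
By Theorem \ref{t:A} and Example \ref{ex:equi}, a counterexample to the Weinstein conjecture cannot be equicontinuous. The next statement is a quantitative version, in the spirit of the growth gap of \cite{PS}. Let $\Gamma(t)$ be the largest Lipschitz constant of the maps $\varphi_s$ with $0\le s\le t$.

\begin{corollary}
If a rational Hamiltonian structure has no closed characteristic, then there is $c>0$ such that $\Gamma(t)\ge c\,(\log t)^{1/(2n-1)}$ for all $t\geq 1$.
\end{corollary}

\begin{proof}
Take $\e$ from Theorem \ref{t:A}. The maps $\varphi_0,\varphi_1,\dots,\varphi_{\lfloor t\rfloor}$ are pairwise at uniform distance at least $\e$, since otherwise there would be an $\e$-return. Fix an $\e/5$-net in $M$ with $K\geq 2$ points. Choose also an $\e/(5\Gamma(t))$-net with at most $K'\Gamma(t)^{2n-1}$ points, where $K'$ does not depend on $t$. For each of the maps, and each point of the second net, record a point of the first net nearest to its image. Two maps with the same record are $4\e/5$-close. Hence $t\le K^{K'\Gamma(t)^{2n-1}}$.
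\end{proof}

\subsection{Symplectomorphisms}
Let $\psi$ be a symplectomorphism of a closed connected symplectic manifold. Its mapping torus carries a Hamiltonian structure, whose closed characteristics are the periodic orbits of $\psi$. If $\psi^{m_j}\to\mathrm{id}$ uniformly for some positive integers $m_j$, then the suspension flow is rigid. Theorem \ref{t:A} gives the following.

\begin{corollary}
If the mapping torus of $\psi$ is rational and $\psi^{m_j}\to\mathrm{id}$ uniformly, then $\psi$ has a periodic point.
\end{corollary}

\subsection{Reeb chords}
There is a relative version of Theorem \ref{t:A}, for which it is enough that the Legendrian alone returns, as a set.

\begin{proposition}
Let $\Lambda$ be a closed connected Legendrian submanifold in a manifold with a contact form and a complete Reeb flow $\varphi_t$. There is a neighborhood $U$ of $\Lambda$ such that, if $\varphi_T(\Lambda)\subset U$ for some $T\ge1$, then $\Lambda$ has a Reeb chord.
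\end{proposition}

\begin{proof}
Choose $U=D^*\Lambda\times(-c,c)$ with the contact form $dz-p\,dq$, where $D^*\Lambda$ is a small disc bundle and $c<1/2$. The projection of $\varphi_T(\Lambda)$ to $T^*\Lambda$ is an exact Lagrangian immersion. A double point gives a chord of $\varphi_T(\Lambda)$, and hence one of $\Lambda$. If there is no double point, then the projection meets the zero section by Theorem \ref{t:gr}. In this case $\varphi_T(x)=\varphi_z(x')$ for some $x,x'\in\Lambda$ and $|z|<c$. This is a chord of length $T-z>0$.
\end{proof}

\appendix
\section{Lusternik--Schnirelmann theory in a block}\label{s:app}

The following lemma is a form of the cup-length estimate of \cite{CZ}. Let $N$ be a compact manifold with corners, and $F$ a smooth function whose critical set $K$ lies in the interior. Let $Z$ be a vector field which vanishes on $K$, satisfies $dF(Z)>0$ elsewhere, and is transverse to every face. Denote by $N^-$ the union of the faces through which $-Z$ points outwards. We use Alexander--Spanier cohomology with coefficients in a field.

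\begin{lemma}\label{l:ls}
Let $\mu\in H^*(N,N^-)$, and let $\alpha_1,\dots,\alpha_\ell\in H^*(N)$ vanish on a closed neighborhood $O$ of $K$. If $\mu\alpha_1\cdots\alpha_\ell\neq0$, then $F$ has at least $\ell+1$ critical values.
\end{lemma}

\begin{proof}
Suppose that the critical values are $c_1<\dots<c_m$ with $m\le\ell$, and put $c_{m+1}=\infty$. Set $N_c=N^-\cup\{F\le c\}$. The flow of $-Z$, stopped on reaching $N^-$, is a continuous semiflow by transversality. It fixes $N^-$ and preserves each $N_c$. For $c<c_1$ it deforms $N_c$ into $N^-$ in finite time. By the usual deformation lemma, for $c<c_{j+1}$ it deforms $N_c$ into $N_{c'}\cup O$ for some $c'<c_j$.

We show by induction on $j$ that $\mu\alpha_1\cdots\alpha_j$ vanishes on $(N_c,N^-)$ for all $c<c_{j+1}$. The case $j=0$ follows from the first deformation. For the inductive step, $\mu\alpha_1\cdots\alpha_{j-1}$ lifts to $H^*(N,N_{c'})$ and $\alpha_j$ lifts to $H^*(N,O)$. Their product lifts to $H^*(N,N_{c'}\cup O)$, so the second deformation shows that it vanishes on $(N_c,N^-)$. For $j=m$ and large $c$ we obtain $\mu\alpha_1\cdots\alpha_m=0$, a contradiction.
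\end{proof}

\begin{thebibliography}{BEHWZ}

\bibitem[ACH]{ACH} C Abbas, K Cieliebak, H Hofer, \emph{The Weinstein conjecture for planar contact structures in dimension three}, Comment. Math. Helv. 80 (2005).

\bibitem[AK]{AK} D Anosov, A Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem[BR]{BR} A Banyaga, P Rukimbira, \emph{Weak stability of almost regular contact foliations}, J. Geom. 50 (1994).

\bibitem[Bo]{Bo} M Bottkol, \emph{Bifurcation of periodic orbits on manifolds, and Hamiltonian systems}, J. Differential Equations 37 (1980).

\bibitem[BEHWZ]{BEHWZ} F Bourgeois, Y Eliashberg, H Hofer, K Wysocki, E Zehnder, \emph{Compactness results in Symplectic Field Theory}, Geom. Topol. 7 (2003) 799--888.

\bibitem[Ch]{Ch} M Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris 298 (1984).

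\bibitem[CGG]{CGG} E \c Cineli, V Ginzburg, B G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures}, arXiv:2410.13093.

\bibitem[CZ]{CZ} C Conley, E Zehnder, \emph{The Birkhoff--Lewis fixed point theorem and a conjecture of V\,I Arnold}, Invent. Math. 73 (1983).

\bibitem[FSZ]{FSZ} M Fraser, S Sandon, B Zhang, \emph{Contact non-squeezing at large scale via generating functions}, preprint (2023).

\bibitem[Fu]{Fu} F\,B Fuller, \emph{An index of fixed point type for periodic orbits}, Amer. J. Math. 89 (1967).

\bibitem[Gi1]{Gi1} V Ginzburg, \emph{New generalizations of Poincar\'e's geometric theorem}, Funct. Anal. Appl. 21 (1987).

\bibitem[Gi2]{Gi2} V Ginzburg, \emph{On closed trajectories of a charge in a magnetic field. An application of symplectic geometry}, in: Contact and symplectic geometry, Cambridge Univ. Press (1996).

\bibitem[Gi3]{Gi3} V Ginzburg, \emph{A smooth counterexample to the Hamiltonian Seifert conjecture in $\R^6$}, Internat. Math. Res. Notices (1997).

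\bibitem[Gr]{Gr} M Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985) 307--347.

\bibitem[Ho]{Ho} H Hofer, \emph{Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three}, Invent. Math. 114 (1993).

\bibitem[Hu]{Hu} M Hutchings, \emph{Elementary spectral invariants and three-dimensional Reeb dynamics}, arXiv:2605.12958.

\bibitem[Ka]{Ka} A Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. 7 (1973).

\bibitem[Ke]{Ke} E Kerman, \emph{Rigid constellations of closed Reeb orbits}, Compos. Math. 153 (2017).

\bibitem[MO]{MO} C Membrez, E Opshtein, \emph{$C^0$-rigidity of Lagrangians and punctured holomorphic disks in the cotangent bundle}, Compos. Math. 157 (2021).

\bibitem[Mo]{Mo} J Moser, \emph{Periodic orbits near an equilibrium and a theorem by Alan Weinstein}, Comm. Pure Appl. Math. 29 (1976).

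\bibitem[PS]{PS} L Polterovich, M Sodin, \emph{A growth gap for diffeomorphisms of the interval}, J. Anal. Math. 92 (2004).

\bibitem[Ru]{Ru} P Rukimbira, \emph{Topology and closed characteristics of K-contact manifolds}, Bull. Belg. Math. Soc. Simon Stevin 2 (1995).

\bibitem[S4]{S4} \emph{A smooth counterexample to the Hamiltonian Seifert conjecture in dimension four}, arXiv:2612.39742.

\bibitem[Sa]{Sa} S Sandon, \emph{A Morse estimate for translated points of contactomorphisms of spheres and projective spaces}, Geom. Dedicata 165 (2013).

\bibitem[Se]{Se} H Seifert, \emph{Closed integral curves in 3-space and isotopic two-dimensional deformations}, Proc. Amer. Math. Soc. 1 (1950).

\bibitem[Si]{Si} J-C Sikorav, \emph{Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne}, Comment. Math. Helv. 62 (1987).

\bibitem[Ta]{Ta} C\,H Taubes, \emph{The Seiberg--Witten equations and the Weinstein conjecture}, Geom. Topol. 11 (2007).

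\bibitem[Th]{Th} D Th\'eret, \emph{A complete proof of Viterbo's uniqueness theorem on generating functions}, Topology Appl. 96 (1999).

\bibitem[Vi]{Vi} C Viterbo, \emph{A proof of Weinstein's conjecture in $\R^{2n}$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).

\bibitem[We1]{We1} A Weinstein, \emph{Lagrangian submanifolds and Hamiltonian systems}, Ann. of Math. 98 (1973).

\bibitem[We2]{We2} A Weinstein, \emph{Bifurcations and Hamilton's principle}, Math. Z. 159 (1978).

\bibitem[We3]{We3} A Weinstein, \emph{On the hypotheses of Rabinowitz' periodic orbit theorems}, J. Differential Equations 33 (1979).

\bibitem[We4]{We4} A Weinstein, \emph{$C^0$ perturbation theorems for symplectic fixed points and Lagrangian intersections}, in: S\'eminaire sud-rhodanien de g\'eom\'etrie III, Hermann (1984).

\bibitem[Ze]{Ze} E Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, in: Periodic solutions of Hamiltonian systems and related topics, Reidel (1987).

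\end{thebibliography}
\end{document}
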